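\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,enumerate,fullpage}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\wh}{\widehat}
\newcommand{\m}{\mathfrak m}
\newcommand{\SK}{\operatorname{SK}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\EE}{\operatorname{E}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\ind}{\operatorname{ind}}

\title{Refined patching with a parameter\\ and Suslin's conjecture on $\SK_1$}
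\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We add a formal parameter to patching over fields, and combine it with the refinement of patches by blowing up, to obtain a local-global principle for reduced Whitehead groups. It follows that Suslin's conjecture on the vanishing of $\SK_1$ in cohomological dimension three holds for function fields of $p$-adic curves, for all algebras of index prime to $p$. The same is shown for function fields of curves over complete discretely valued fields, and for fraction fields of two-dimensional complete local domains, whenever the residue field has cohomological dimension at most one.
\end{abstract}

\section{Introduction}

This paper applies the refinement of patches, introduced by Harbater, Hartmann and Krashen in \cite{HHK:Ref}, to the reduced Whitehead group
\[\SK_1(A)=\ker\bigl(\Nrd:K_1(A)\to F^\times\bigr)\]
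of a central simple algebra $A$ over a field $F$. For a division algebra, this group measures whether every element of reduced norm one is a product of commutators.

The group vanishes over fields of cohomological dimension at most two, and Platonov \cite{Pla} showed that it need not vanish in dimension four. Suslin \cite{Sus91} conjectured that it always vanishes in dimension three. We study this conjecture in the following two situations, where $k$ denotes the residue field of $R$:
\begin{enumerate}[(i)]
\item $F$ is a function field in one variable over the fraction field of a complete discrete valuation ring $R$;
\item $F$ is the fraction field of a two-dimensional complete Noetherian local domain $R$.
\end{enumerate}

\begin{thm}\label{main}
In either situation, let $A$ be a central simple $F$-algebra whose index is invertible in $k$. Suppose that $\cd_\ell(k)\le1$ for every prime $\ell$ dividing the index. Then $\SK_1(A)=0$.
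\end{thm}

No assumption is made on the period of $A$ or on the roots of unity in $F$. If $k$ has characteristic zero and $\cd(k)\le 1$, for instance if $k$ is $\mathbb C(s)$ or $\mathbb Q^{\mathrm{ab}}$, then the theorem proves Suslin's conjecture for all algebras over $F$. For finite residue fields it gives:

\begin{cor}\label{padic}
Let $F$ be a finite extension of $\mathbb Q_p(x)$, of $\mathbb F_p((t))(x)$, of $\mathbb F_p((x,y))$, or of the fraction field of $\mathbb Z_p[[x]]$. Then $\SK_1(A)=0$ for every central simple $F$-algebra $A$ whose index is not divisible by $p^2$.
\end{cor}

Our method does not settle the case of index divisible by $p^2$. The hypothesis on $\cd_\ell(k)$ cannot be weakened to $\cd_\ell(k)\le2$; see Remark~\ref{sharp}.

Suslin's conjecture was known for square-free index by Wang \cite{Wang}, and for index four in characteristic not two by Rost and Merkurjev (see \cite{Mer}). Soman \cite{Som} proved it for a class of henselian fields. The closest earlier result is that of Bhaskhar \cite{Bha}. She used patching to prove the conjecture over function fields of $p$-adic curves, for algebras of prime period $\ell\ne p$, assuming that the field contains a primitive $\ell^2$-th root of unity. See \cite{Pei} for recent work on the unitary analog, and \cite{PPS} for the image of the reduced norm over these fields.

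Theorem~\ref{main} is deduced from a local-global principle (Theorem~\ref{abstract}), which is valid for any residue field. It says that $\SK_1(A)$ is detected on a system of patches, provided that $K_2$ of the algebra is generated by symbols on the overlaps.

From \cite{HHK:Ref} we take the idea of replacing a patch on which an object is not yet understood by the patches on the exceptional divisor of a blow-up. Repeating this, we make a given class in $\SK_1(A)$ vanish on every patch. The new ingredient is a way to conclude that the class itself vanishes. A trivialization on a patch is a path from the identity to the given element. On an overlap two such paths form a loop, which has a class in $K_2$. We factor this loop, using power series in the parameter of the path. The result is a global path that is no longer polynomial, but a rigidity argument shows that its endpoints still have the same class.

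Section~\ref{abs} proves the local-global principle for abstract diamonds of rings. Section~\ref{geom} constructs such diamonds from models of $F$ and shows how to refine them. In Section~\ref{app} we compute $K_2$ on the overlaps and obtain the results stated above.

\section{Patching with a parameter}\label{abs}

This section proves Theorem~\ref{abstract} in an abstract setting. The proof rests on three lemmas, concerning factorization, approximation and rigidity.

Throughout the section, $R$ is a complete normal Noetherian local domain with maximal ideal $\m$ and residue field $k$. We fix a non-zero $t\in\m$, a field $F$ containing $R$, and a central simple $F$-algebra $A$. For a commutative $F$-algebra $F'$ we write $A_{F'}=A\otimes_FF'$, and $\SL_r(A_{F'})$ is the group of $r\times r$ matrices of reduced norm one. Recall that $\SK_1(A)$ depends only on the Brauer class, is killed by $\ind(A)$, and is the direct sum of the corresponding groups for the primary components of $A$ (\cite[\S23]{Dra}).

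Our paths will be parametrized by a variable $\tau$, with endpoints $\tau=0$ and $\tau=t$. We put $\omega=\tau(\tau-t)$.

\subsection{Complete diamonds}

As in \cite{HHK:Ref}, a diamond $(F\le F_1,F_2\le F_0)$ is a commutative square of inclusions of rings. Here each $F_i$ will be a finite product of fields.

\begin{defn}\label{diamond}
A \emph{complete diamond} over $R$ is such a diamond, together with Noetherian $t$-adically complete $R$-subalgebras $R_i\subset F_i$, with $R_1,R_2\subset R_0$, such that the following hold.
\begin{enumerate}[(a)]
\item $F_0$ is a product of complete discretely valued fields $F_\wp$, the ring $R_0$ is the product of their valuation rings, and $F_2$ is dense in $F_0$.
\item There are finitely generated $R_i$-submodules $M_i\subset F_i$, for $i=1,2$, with $M_1+M_2=R_0$.
\item If $N_i\subset F_i$ is a finitely generated $R_i$-submodule for $i=1,2$, then $N_1\cap N_2$ is a finitely generated $R$-submodule of $F$.
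\end{enumerate}
\end{defn}

Let $F_i\{\tau\}\subset F_i[[\tau]]$ be the union of the modules $N[[\tau]]$, where $N$ ranges over the finitely generated $R_i$-submodules of $F_i$. This is a ring containing $F_i[\tau]$. Define $F\{\tau\}$ in the same way, using $R$-submodules of $F$. Then $F\{\tau\}=F\otimes_RR[[\tau]]$, and condition (c) gives
\begin{equation}\label{intersect}
F_1\{\tau\}\cap F_2\{\tau\}=F\{\tau\}.
\end{equation}
By completeness, elements of these rings can be evaluated at $\tau=t$, compatibly with the inclusions.

\subsection{Factorization and approximation}

Fix $r\ge2$. The matrices of reduced trace zero in $M_r(A)$ are spanned by the matrices $ae_{jk}$ and their conjugates $(1+be_{kj})\,ae_{jk}\,(1-be_{kj})$, for $j\ne k$ and $a,b\in A$. Indeed, the diagonal part of such a conjugate is $ba\,e_{kk}-ab\,e_{jj}$, and the kernel of the reduced trace on $A$ is $[A,A]$. Choose a basis $\nu_1,\dots,\nu_d$ of this space from among these matrices, and set
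\[\phi(x)=(1+x_1\nu_1)\cdots(1+x_d\nu_d).\]
Since $\nu_i^2=0$, both $\phi$ and $\phi^{-1}$ are polynomial maps into $\SL_r(A)$. Let $\nu_0$ have reduced trace one. In this subsection, congruences of matrices refer to coordinates in the basis $\nu_0,\dots,\nu_d$.

The next lemma adapts the method of \cite[Theorem~2.5]{HHK} to a group that need not be rational, and adds the parameter $\tau$.

\begin{lem}\label{factor}
Let $F_0\supset F$ be a finite product of complete discretely valued fields whose ring of integers $R_0$ is a $t$-adically complete $R$-algebra. Let $M_1,M_2$ be $t$-adically complete $R$-submodules of $R_0$ with sum $R_0$, and let $\rho\in\{1,\omega\}$. Then for all sufficiently large $m$, every $\gamma\in\SL_r(A_{F_0\{\tau\}})$ with $\gamma\equiv1 \bmod t^m\rho R_0[[\tau]]$ can be written as
\[\gamma=\phi(x)\phi(y),\qquad x\in(t^m\rho M_1[[\tau]])^d,\quad y\in(t^m\rho M_2[[\tau]])^d.\]
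\end{lem}

\begin{proof}
Write $\phi(x)\phi(y)=1+\sum_{i=0}^d\Psi_i(x,y)\nu_i$. Modulo terms of degree at least two, we have $\Psi_0=0$ and $\Psi_i=x_i+y_i$ for $i\ge1$. In the same sense $\Nrd(1+\sum z_i\nu_i)=1+z_0$. Choose $c\ge1$ such that $t^{c-1}$ multiplies all coefficients of these polynomials into $R_0$, and let $m\ge c$.

Write $\gamma=1+\sum\gamma_i\nu_i$. We solve $\Psi_i(x,y)=\gamma_i$ for $i\ge1$ by successive approximation, starting from $x=y=0$. Suppose that the errors lie in $t^{m+j}\rho R_0[[\tau]]$. Split each error into terms in $t^{m+j}\rho M_1[[\tau]]$ and $t^{m+j}\rho M_2[[\tau]]$, and add these to $x_i$ and $y_i$. The new errors come from the terms of degree at least two, so they lie in
\[t^{1-c}\cdot t^m\cdot t^{m+j}\rho R_0[[\tau]]\ \subset\ t^{m+j+1}\rho R_0[[\tau]].\]
The process converges because $M_1$ and $M_2$ are complete.

Now $\gamma$ and $\phi(x)\phi(y)$ agree except possibly in the coordinate of $\nu_0$, and both are congruent to $1$ modulo $t^mR_0[[\tau]]$. So the difference of their reduced norms is $\gamma_0-\Psi_0(x,y)$ times an element of $1+tR_0[[\tau]]$. Both reduced norms equal one, and hence $\gamma_0=\Psi_0(x,y)$.
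\end{proof}

We next describe the loops to which the lemma will be applied; the relation between loops and $K_2$ goes back to \cite{KV}. For an $F$-algebra $B$, let $\Phi(B)$ be the free group on the symbols $x_{ij}(b)$, with $i\ne j$ and $b\in B$. Its quotient by the Steinberg relations is $\St(B)$, and $K_2(B)$ is the kernel of the map from $\St(B)$ onto the elementary group $\EE(B)$ (see \cite{Mil}). Sending $x_{ij}(b)$ to $1+(\tau/t)be_{ij}$ defines a homomorphism
\[\Phi(B)\to\EE(B[\tau]),\qquad w\mapsto w(\tau).\]
Here $w(0)=1$, and $w(t)$ is the image of $w$ in $\EE(B)$.

Commuting units $a,b\in M_s(B)$ have a Steinberg symbol $\{a,b\}\in K_2(M_s(B))=K_2(B)$. By \cite[\S9]{Mil} it is represented by a word $\sigma(a,b)\in\Phi(B)$ whose shape depends only on $s$. Up to sign, the arguments in this word are entries of $1$, $a^{\pm1}$, $b^{\pm1}$ and $(ab)^{\pm1}$.

\begin{defn}\label{dec}
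Let $K_2^{\mathrm{dec}}(A)\subset K_2(A)$ be the subgroup generated by the symbols $\{a,b\}$, where $a,b$ are units of a commutative \'etale $F$-subalgebra of $\End_A(S)$, for some non-zero finitely generated $A$-module $S$. We say that $K_2(A)$ is \emph{decomposable} if it equals this subgroup.
\end{defn}

This condition depends only on the Brauer class of $A$. By adding a summand on which $a,b$ act as the identity, one may always take $S$ to be free. Moreover
\begin{equation}\label{multiples}
\ind(A)\cdot K_2(A)\subset K_2^{\mathrm{dec}}(A).
\end{equation}
For if $E$ is a separable splitting field of degree $\ind(A)$, then multiplication by $\ind(A)$ factors through the transfer $K_2(E)\cong K_2(A_E)\to K_2(A)$. This transfer is induced by the action of $E$ on a simple $A_E$-module, and $K_2(E)$ is generated by symbols.

\begin{lem}\label{approx}
Given a complete diamond, suppose that each $K_2(A_{F_\wp})$ is decomposable. Let $w\in\Phi(A_{F_0})$ satisfy $w(t)=1$. Then for all sufficiently large $r$ and every $m$, there is $w'\in\Phi(A_{F_2})$ with $w'(t)=1$, such that $w(\tau)$ and $w'(\tau)$ lie in $\SL_r(A_{F_0[\tau]})$ and
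\[w(\tau)w'(\tau)^{-1}\equiv1\ \bmod\ t^m\omega R_0[\tau].\]
\end{lem}

\begin{proof}
We have $K_2(A_{F_0})=\prod_\wp K_2(A_{F_\wp})$, and an \'etale algebra over an infinite field has a single generator. So $K_2(A_{F_0})$ is generated by symbols $\{p(\theta),q(\theta)\}$, with $\theta\in M_s(A_{F_0})$ and $p,q\in F_0[X]$. Hence, in the free group, $w$ is a product of words $\sigma(p(\theta),q(\theta))^{\pm1}$ and of conjugates $vu^{\pm1}v^{-1}$ of Steinberg relators $u$.

This expression depends on finitely many parameters in $F_0$. They are the coordinates of the matrices $\theta$, the coefficients of the polynomials $p,q$, and the coordinates of the free variables in the words $u$ and $v$. For \emph{any} values of the parameters such that the matrices $p(\theta),q(\theta)$ are invertible, the expression is a word that maps to $1$ in the elementary group.

Since $F_2$ is dense in $F_0$, we may choose nearby parameters in $F_2$. Let $w'$ be the resulting word; the matrices $p(\theta),q(\theta)$ are then invertible over $A_{F_2}$, as one sees from their reduced norms. The size and the degree of $w'(\tau)^{\pm1}$ are bounded independently of the choice, and the coefficients depend continuously on the parameters. So we can make the coordinates of $w(\tau)w'(\tau)^{-1}-1$ lie in $t^mR_0[\tau]$. They vanish at $0$ and at $t$, and so they are divisible in $t^mR_0[\tau]$ by the monic polynomial $\omega$.
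\end{proof}

\subsection{Rigidity}

The proof of the following lemma is the rigidity argument of Suslin, Gabber and Gillet--Thomason (\cite{Sus84}, \cite{Gab}, \cite{GT}), applied with coefficients in $A$.

\begin{lem}\label{rigid}
Let $n$ be an integer that is invertible in $R$.
\begin{enumerate}[(a)]
\item If $\xi\in K_j(A_{F\{\tau\}})$, then $\xi(t)-\xi(0)\in nK_j(A)$.
\item If $\ind(A)$ divides $n$ and $h\in\SL_r(A_{F\{\tau\}})$, then $h(t)$ and $h(0)$ have the same class in $K_1(A)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $R'$ be the henselization of $R[\tau]$ at $(\m,\tau)$. It is excellent, with completion $R[[\tau]]$. By Popescu's theorem \cite{Pop}, $R[[\tau]]$ is a filtered colimit of smooth $R'$-algebras. So $\xi$ (resp.\ $h$) is defined over $A\otimes_RS$ for one such algebra $S$. The map $S\to R[[\tau]]/(\omega)=R'/(\omega)$ lifts to $S\to R'$, since $R'$ is henselian. We may therefore assume, without changing the values at $0$ and $t$, that $\xi$ (resp.\ $h$) is defined over $A\otimes_R\mc O(Y)$, where $Y$ is a connected affine \'etale neighborhood of the point $(\m,\tau)$ of $\mathbb A^1_R$. The two evaluations are given by sections $s_0,s_1\in Y(R)$ through the same closed point.

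Let $\bar Y$ be the normalization of $\mathbb P^1_R$ in the function field of $Y$. Let $\iota:Y\to\bar Y$ be the open immersion, and $Z$ its reduced complement. The Cartier divisor $s_1-s_0$ has a class in the group $\Pic(\bar Y,Z)$ of line bundles trivialized along $Z$. The Kummer sequence and proper base change give
\[\Pic(\bar Y,Z)/n\ \hookrightarrow\ H^2(\bar Y,\iota_!\mu_n)\ \cong\ H^2(\bar Y_k,\iota_!\mu_n).\]
The divisor $s_1-s_0$ restricts to zero on $\bar Y_k$, so its class is divisible by $n$.

The smooth curve $Y_F$ is connected, since the generic fiber of $Y$ is connected and has a rational point. Let $C$ be its regular projective model. Pulling back to $C$, we obtain
\[s_1-s_0=n\sum_y m_y\,y+\operatorname{div}(f),\]
where the points $y$ lie on $Y_F$, and $f\in F(C)^\times$ takes the value $1$ at each point of $C\smallsetminus Y_F$.

The localization sequence for $A\otimes\mc O_C$-modules (\cite{Qui}) gives residue maps $\partial_y$ satisfying the reciprocity law $\sum_{y\in C}\Cor_{F(y)/F}\,\partial_y=0$; compare \cite[\S2]{Ros}. Apply this to $\{f\}\cdot\xi\in K_{j+1}(A_{F(C)})$. At a point $y$ of $Y_F$ the residue is $v_y(f)\xi(y)$. At any other point it is $\pm\{f(y)\}\cdot\partial_y\xi=0$. Therefore
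\[\xi(t)-\xi(0)=n\sum_ym_y\Cor_{F(y)/F}\xi(y),\]
which proves (a). For (b), take $\xi$ to be the class of $h$. Then each $\xi(y)$ lies in $\SK_1(A_{F(y)})$, and so is killed by $n$.
\end{proof}

\subsection{A local-global principle}

\begin{thm}\label{abstract}
Let $(F\le F_1,F_2\le F_0)$ be a complete diamond over $R$. Suppose that $\ind(A)$ is invertible in $R$, and that $K_2(A_{F_\wp})$ is decomposable for each factor $F_\wp$ of $F_0$. Then the map
\[\SK_1(A)\to K_1(A_{F_1})\times K_1(A_{F_2})\]
is injective.
\end{thm}

\begin{proof}
Let $g$ be a matrix of reduced norm one that represents a class in the kernel. Choose $w_i\in\Phi(A_{F_i})$ with $w_i(t)=g$ for $i=1,2$, and put $w=w_1^{-1}w_2\in\Phi(A_{F_0})$. Fix $r$ large enough for Lemma~\ref{approx} and for the matrices $w_i(\tau)$. Then fix $m$ large enough for Lemma~\ref{factor}, with $\rho=\omega$ and the modules $M_i$ of Definition~\ref{diamond}(b). These two lemmas provide $w'\in\Phi(A_{F_2})$ and vectors $x,y$, with entries in $\omega F_1\{\tau\}$ and $\omega F_2\{\tau\}$ respectively, such that
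\[w_1(\tau)^{-1}w_2(\tau)w'(\tau)^{-1}=\phi(x)\phi(y).\]
Consider the matrix
\[h=w_1(\tau)\phi(x)=w_2(\tau)w'(\tau)^{-1}\phi(y)^{-1}.\]
It is defined over both $F_1\{\tau\}$ and $F_2\{\tau\}$, so $h\in\SL_r(A_{F\{\tau\}})$ by (\ref{intersect}). Since $x$ vanishes at both endpoints, $h(0)=1$ and $h(t)=g$. By Lemma~\ref{rigid}(b), the class of $g$ is trivial.
\end{proof}

\section{Patches and their refinements}\label{geom}

We now return to situations (i) and (ii) of the introduction. We show that partitions of the closed fiber of a model give complete diamonds (Proposition~\ref{patch}), and that these can be refined to suit a given class in $K_1(A)$ (Proposition~\ref{refine}). In situation (ii) the closed fiber is an exceptional divisor, as in \cite[Proposition~3.10]{HHK:Ref}.

\subsection{Setup}

In situation (ii), replace $R$ by its normalization. This is again a complete local domain, and $k$ is replaced by a finite extension. In both situations fix a non-zero $t\in\m$.

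A \emph{model} of $F$ is a regular integral projective $R$-scheme $\mc X$ with function field $F$, on which the ideal $\m\mc O_{\mc X}$ is invertible. Models exist by \cite{Lip}, and the blow-up of a model at a closed point is again a model. The reduced closed fiber $X$ of $\mc X$ is a projective curve over $k$. For a closed point $P\in X$, let $\wh R_P$ be the complete local ring of $\mc X$ at $P$, and $F_P$ its fraction field.

A \emph{partition} of $X$ is obtained as follows. For each irreducible component of $X$, choose an affine open set $V\subset\mc X$ that meets this component and no other. Put $U=V\cap X$, let $\wh R_U$ be the $\m$-adic completion of $\mc O(V)$, and let $F_U$ be its fraction field. Write $\mc U$ for the collection of these sets $U$, and $\mc P$ for the finite complement of their union in $X$. For $\xi\in\mc U\cup\mc P$, the ring $\wh R_\xi$ is a regular domain of dimension two.

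A \emph{branch} at $P\in\mc P$ is a height one prime $\wp$ of $\wh R_P$ that contains $\m$. Let $F_\wp$ be the completion of $F_P$ at $\wp$, and $\wh R_\wp$ its valuation ring. The residue field of $F_\wp$ is itself a complete discretely valued field, whose residue field is finite over $k$. If $\wp$ lies on the closure of $U$, then there is a natural map $\wh R_U\to\wh R_\wp$.

\begin{lem}\label{denominators}
For $\xi\in\mc U\cup\mc P$, no non-zero prime of $\wh R_\xi$ lies over the generic point of $\mc X$. Hence $F_\xi=F\cdot\wh R_\xi$, and the maps $\wh R_U\to\wh R_\wp$ are injective.
\end{lem}

\begin{proof}
Suppose that $\mathfrak q$ is such a prime. It does not contain $\m$, so $\wh R_\xi/(\mathfrak q+\m\wh R_\xi)$ has dimension zero and is finite over $k$. By completeness, $\wh R_\xi/\mathfrak q$ is finite over $R$. It has dimension at most one, and its fraction field contains $F$. Thus $\dim R\le1$ and $F$ is algebraic over the fraction field of $R$, which holds in neither situation. The remaining assertions follow, since the generic fiber of $\operatorname{Spec}\wh R_\xi\to\mc X$ is then a single point.
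\end{proof}

\subsection{Patching}

Given a partition, put
\[F_1=\prod_{U\in\mc U}F_U,\qquad F_2=\prod_{P\in\mc P}F_P,\qquad F_0=\prod_\wp F_\wp,\]
and let $R_1,R_2,R_0$ be the corresponding products of the rings $\wh R_U,\wh R_P,\wh R_\wp$. The next result is an additive form of the patching assertions in \cite[Propositions~3.7 and~3.10]{HHK:Ref}.

\begin{prop}\label{patch}
These rings form a complete diamond over $R$.
\end{prop}

\begin{proof}
Condition (a) of Definition~\ref{diamond} follows from weak approximation for the branches at each $P$.

Let $D$ be a divisor on $\mc X$, let $\mc L=\mc O(D)$, and let $\mc L_i\subset F_i$ be the $R_i$-module generated by $\mc L$. We claim that there is an exact sequence
\begin{equation}\label{cech}
0\to H^0(\mc X,\mc L)\to\mc L_1\oplus\mc L_2\to\mc L_0\to H^1(\mc X,\mc L)\to0,
\end{equation}
where the middle map is the difference of the inclusions.

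Let $X_j\subset\mc X$ be defined by $\m^j$. It is a curve without embedded points, and $X_j\smallsetminus\mc P$ is affine. So $\mc L|_{X_j}$ embeds in the direct image of its restriction to $X_j\smallsetminus\mc P$, and this direct image has no higher cohomology. The cokernel is supported on $\mc P$ and is unchanged by completion at these points. Its global sections are therefore the cokernel of $\mc L_2/\m^j\to\mc L_0/\m^j$. This gives the analog of (\ref{cech}) on $X_j$. The two middle terms form surjective inverse systems, and the outer terms have finite length. We may thus pass to the limit, and the theorem on formal functions proves the claim.

For condition (b), choose an ample $\mc L$ with $H^1(\mc X,\mc L)=0$. We may represent it by a divisor $D$ that contains no component of $X$. Then $\mc L_0=R_0$, and we take $M_i=\mc L_i$.

For condition (c), Lemma~\ref{denominators} provides a divisor $D$ with $N_i\subset\mc L_i$ for $i=1,2$. Then $N_1\cap N_2$ is contained in $H^0(\mc X,\mc L)$, which is a finitely generated $R$-submodule of $F$.
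\end{proof}

\subsection{Refinement}

For a valuation $v$ of $F$, let $F_v^h$ denote the henselization. We say that $v$ \emph{dominates} $R$ if its valuation ring does. The first step of the following proof is as in \cite[Proposition~5.8]{HHK:H1}.

\begin{prop}\label{refine}
Let $\alpha\in K_1(A)$ be a class that vanishes over $F_v^h$ for every valuation $v$ of $F$ dominating $R$. Then there are a model and a partition of its closed fiber such that $\alpha$ vanishes over $F_\xi$ for every $\xi\in\mc U\cup\mc P$.
\end{prop}

\begin{proof}
Let $\mc X$ be any model, and let $\eta$ be the generic point of a component of $X$. The class $\alpha$ vanishes over the fraction field of the henselization of $\mc O_{\mc X,\eta}$. So it vanishes over $F\otimes_{\mc O(V)}\mc O(V')$, for some affine open neighborhood $V$ of $\eta$ and some affine \'etale neighborhood $V'\to V$ of $\eta$ with trivial residue extension. After shrinking $V$, the map $V'\to V$ has a section over $U=V\cap X$. This section lifts to $\wh R_U$, and so $\alpha$ vanishes over $F_U$. It then also vanishes over $F_P$ for each closed point $P\in U$.

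Call a closed point $P$ \emph{bad} if $\alpha$ does not vanish over $F_P$. We have just shown that every model has only finitely many bad points, and that a model with none has a partition as required.

Blow up all the bad points, and repeat. Each bad point on the new model lies over a bad point on the previous one. If the process never stops, then by finiteness there is an infinite sequence of bad points $P_0,P_1,\dots$, each lying on the exceptional curve over its predecessor. By Abhyankar's lemma on quadratic transforms of two-dimensional regular local rings (\cite[Lemma~12]{Abh}), the union of their local rings is the ring of a valuation $v$ of $F$. This valuation dominates $R$, and $F_v^h$ is the direct limit of the fraction fields of the henselian local rings at the points $P_j$. Thus $\alpha$ vanishes over one of these fields, and hence over $F_{P_j}$. This is a contradiction.
\end{proof}

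\section{Applications to reduced Whitehead groups}\label{app}

To apply the above results we need two local statements: the decomposability of $K_2$ at the branches, and the vanishing of $\SK_1$ at the valuations. Throughout, $\ell$ is a prime. We use the following known facts for a field $E$ of characteristic other than $\ell$ with $\cd_\ell(E)\le2$, and a central simple $E$-algebra $B$ of $\ell$-power index:
\begin{equation}\label{cd2}
\Nrd:K_1(B)\to E^\times\ \text{ is bijective.}
\end{equation}
Surjectivity is \cite[Theorem~24.8]{Sus85}. For injectivity one may pass to a maximal prime-to-$\ell$ extension of $E$. There all reduced norms over all finite extensions are surjective, and then $\SK_1$ vanishes by \cite{Yan}.

\subsection{Decomposability at the branches}

In this subsection $L$ is a complete discretely valued field, with valuation ring $\mc O$, uniformizer $t$ and residue field $\kappa$. We begin with a rigidity statement for orders. For division algebras over local fields, see \cite{SY} for results of this type in all degrees, and \cite{RS} for the generation of $K_2$ by symbols.

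\begin{lem}\label{order}
Let $\Lambda$ be an $\mc O$-order in a central simple $L$-algebra $A$, with Jacobson radical $J$. Let $n$ be an integer that is invertible in $\mc O$. If $c\in K_2(\Lambda)$ vanishes in $K_2(\Lambda/J)$, then its image in $K_2(A)$ is divisible by $n$.
\end{lem}

\begin{proof}
As usual, $\GL(B,I)$ and $\EE(B,I)$ denote the congruence subgroup and the relative elementary group of an ideal $I$ in a ring $B$.

\emph{Step 1. For each $m\ge1$ there is $m'\ge m$ such that, for $\rho\in\{1,\omega\}$, every element of $\GL(\Lambda[[\tau]],t^{m'}\rho)$ of reduced norm one lies in $\EE(\Lambda[[\tau]],t^m\rho)$.}

The ideal generated by $t^{m'}\rho$ lies in the radical. So modulo $\EE(\Lambda[[\tau]],t^{m'}\rho)$ the element is a $1\times1$ matrix, which we view in $\SL_2$. Apply Lemma~\ref{factor} with $r=2$, $F=F_0=L$, $M_1=\mc O$ and $M_2=0$, choosing the $\nu_i$ with $a,b\in\Lambda$. For $m'$ large, it writes our matrix as $\phi(x)$ with all $x_i\in t^m\rho\,\mc O[[\tau]]$. Each factor $1+x_i\nu_i$ lies in $\EE(\Lambda[[\tau]],t^m\rho)$.

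\emph{Step 2. For each $m\ge1$, after changing $c$ by an element of $nK_2(\Lambda)$, we may assume that $c$ vanishes in $K_2(\Lambda/t^m\Lambda)$.}

Take $m'$ as in Step 1, and put $I=t^m\Lambda$ and $I'=t^{m'}\Lambda$. Lift $c$ to $\tilde c\in K_2(\Lambda,J)$. We use the exact sequence
\[K_2(\Lambda,I)\to K_2(\Lambda,J)\to K_2(\Lambda/I,J/I)\to K_1(\Lambda,I)\]
and its analog for $I'$. The relative $K$-groups of a nilpotent ideal in a $\mathbb Z[1/n]$-algebra are $\mathbb Z[1/n]$-modules (\cite[\S1]{Wei}). So the image of $\tilde c$ in $K_2(\Lambda/I',J/I')$ has the form $nc'$. The boundary of $c'$ in $K_1(\Lambda,I')$ is killed by $n$. Its reduced norm is then an $n$-th root of unity in $1+t\mc O$, and so equals $1$. By Step 1, with $\rho=1$ and $\tau$ set to $0$, this boundary vanishes in $K_1(\Lambda,I)$. Hence the image of $c'$ in $K_2(\Lambda/I,J/I)$ lifts to some $c''\in K_2(\Lambda,J)$, and $\tilde c-nc''$ comes from $K_2(\Lambda,I)$.

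\emph{Step 3. Conclusion.}

Let $m'$ correspond to $m=1$ in Step 1. By Step 2 we may assume that $c$ vanishes in $K_2(\Lambda/t^{m'+1}\Lambda)$. By \cite[Lemma~6.1]{Mil}, $c$ is then a product of conjugates $w\,x_{ij}(a)^{\pm1}w^{-1}$ in $\St(\Lambda)$, with $a\in t^{m'+1}\Lambda$. Replacing each $a$ by $\tau a/t$ gives $c(\tau)\in\St(\Lambda[\tau])$, with $c(0)=1$ and $c(t)=c$.

Let $\gamma$ be the image of $c(\tau)$ in $\EE(\Lambda[\tau])$. It is congruent to $1$ modulo $t^{m'}$, and it equals $1$ at both endpoints. So it is congruent to $1$ modulo $t^{m'}\omega$. By Step 1, $\gamma$ lifts to a product $\tilde\gamma\in\St(\Lambda[[\tau]])$ of conjugates of generators whose arguments are divisible by $\omega$. Then $\xi=c(\tau)\tilde\gamma^{-1}$ lies in $K_2(\Lambda[[\tau]])$, and its values at $0$ and $t$ are the trivial class and $c$. Now apply Lemma~\ref{rigid}(a) with $R=\mc O$ and $F=L$.
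\end{proof}

\begin{prop}\label{step}
Suppose that $\ell$ is invertible in $\kappa$ and that $\cd_\ell(\kappa)\le2$. Suppose also that $K_2$ is decomposable for every central simple algebra of $\ell$-power index over a finite separable extension of $\kappa$. Then $K_2(A)$ is decomposable for every central simple $L$-algebra $A$ of $\ell$-power index.
\end{prop}

\begin{proof}
By Witt's description of the Brauer group of $L$, we may assume that $A=B\otimes_LN$, where $B$ is an unramified division algebra and $N=(\tilde Z/L,\sigma,t)$ is a cyclic algebra. Here $\tilde Z/L$ is unramified, with cyclic residue extension $Z/\kappa$, and both $\deg B$ and $e=[Z:\kappa]$ are powers of $\ell$. Let $\Pi\in N$ be the standard generator, which satisfies $\Pi^e=t$ and induces $\sigma$ on $\tilde Z$.

Let $\Lambda=\mc O_B\otimes_{\mc O}\mc O_N$ be the tensor product of the valuation rings. Then $\Pi\Lambda=\Lambda\Pi$, and $\bar\Lambda=\Lambda/\Pi\Lambda=\bar B\otimes_\kappa Z$ is central simple over $Z$, where $\bar B$ is the residue algebra of $B$. So $\Pi\Lambda$ is the radical of $\Lambda$, and $\Lambda$ is hereditary. By \cite{Qui} there is an exact sequence
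\[K_2(\Lambda)\to K_2(A)\xrightarrow{\ \partial\ }K_1(\bar\Lambda)\to K_1(\Lambda).\]
The resolution $0\to\Pi\Lambda\to\Lambda\to\bar\Lambda\to0$ shows that the last map, followed by reduction to $K_1(\bar\Lambda)$, is $1-\sigma^{\pm1}$. Hence the image of $\partial$ is fixed by $\sigma$.

Let $c\in K_2(A)$. Then $\Nrd(\partial c)\in Z^\times$ is fixed by $\sigma$, and so lies in $\kappa^\times$. By (\ref{cd2}) for $\bar B$, it is the reduced norm of some $\bar u\in\bar B^\times$. By (\ref{cd2}) for $\bar\Lambda$, the class $\partial c$ is then that of $\bar u\otimes1$.

The extension $\kappa(\bar u)/\kappa$ has $\ell$-power degree, so it is separable and lifts to an unramified subfield of $B$. Let $u$ be a unit of this subfield lifting $\bar u$. The subfield and $\Pi$ generate a separable field extension $E\subset A$ of $L$, with uniformizer $\Pi$ and with $\mc O_E\subset\Lambda$. The localization sequences for $\mc O_E$ and $\Lambda$ are compatible, so $\partial\{u,\Pi\}=\pm\partial c$. Thus, modulo $K_2^{\mathrm{dec}}(A)$, we may assume that $c$ comes from $K_2(\Lambda)$.

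By hypothesis, $K_2(\bar\Lambda)$ is generated by symbols from \'etale subalgebras $\bar E\subset M_s(\bar\Lambda)$. The finite \'etale $\mc O$-algebra lifting $\bar E$ is separable, and $\Lambda$ is complete. So the inclusion of $\bar E$ lifts to a homomorphism from this algebra to $M_s(\Lambda)$. The symbols therefore lift to elements of $K_2(\Lambda)$ whose images lie in $K_2^{\mathrm{dec}}(A)$. Subtracting these, we may assume that $c$ comes from the kernel of $K_2(\Lambda)\to K_2(\bar\Lambda)$. Now $c\in K_2^{\mathrm{dec}}(A)$, by Lemma~\ref{order} with $n=\ind(A)$ and by (\ref{multiples}).
\end{proof}

\begin{cor}\label{branches}
In the setting of Section~\ref{geom}, suppose that $\ell$ is invertible in $k$ and that $\cd_\ell(k)\le1$. If $A$ has $\ell$-power index, then $K_2(A_{F_\wp})$ is decomposable for every branch $\wp$ on every model.
\end{cor}

\begin{proof}
Over a finite extension of $k$, every algebra of $\ell$-power index is split, so its $K_2$ is generated by symbols. Hence Proposition~\ref{step} applies to every complete discretely valued field whose residue field is finite over $k$. The residue field of $F_\wp$ and its finite extensions are of this form, and they have $\cd_\ell\le2$. So Proposition~\ref{step} applies a second time, to $F_\wp$.
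\end{proof}

\subsection{Vanishing of $\SK_1$}

We use the following theorem of Soman \cite{Som}. Let $E$ be a henselian valued field with value group $\Gamma$ and residue characteristic other than $\ell$. If $\cd_\ell(E)=3$ and $1\le\dim_{\mathbb F_\ell}\Gamma/\ell\Gamma\le3$, then $\SK_1$ vanishes for every central division $E$-algebra of $\ell$-power index.

\begin{lem}\label{local}
Under the hypotheses of Corollary~\ref{branches}, $\SK_1(A_{F_v^h})=0$ for every valuation $v$ of $F$ that dominates $R$.
\end{lem}

\begin{proof}
Let $\Gamma$ and $\kappa$ be the value group and the residue field of $v$. Let $\delta$ be the transcendence degree of $\kappa$ over $k$. The valuation has a center on the closed fiber of a model. So Abhyankar's inequality (\cite[Theorem~1]{Abh}) gives $\dim_{\mathbb Q}(\Gamma\otimes\mathbb Q)+\delta\le2$. In particular $\delta\le1$, and $\cd_\ell(\kappa)\le1+\delta\le2$. The structure of the inertia group gives
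\[\cd_\ell(F_v^h)\le\cd_\ell(\kappa)+\dim_{\mathbb F_\ell}\Gamma/\ell\Gamma\le(1+\delta)+(2-\delta)=3.\]
If $\cd_\ell(F_v^h)\le2$, we conclude by (\ref{cd2}). Otherwise $\Gamma/\ell\Gamma$ has dimension one or two, and Soman's theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By primary decomposition, we may assume that the index of $A$ is a power of a prime $\ell$. Let $\alpha\in\SK_1(A)$. By Lemma~\ref{local} and Proposition~\ref{refine}, there are a model and a partition such that $\alpha$ vanishes over $F_1$ and over $F_2$. The associated diamond is complete by Proposition~\ref{patch}, and $K_2$ is decomposable at its branches by Corollary~\ref{branches}. So $\alpha=0$ by Theorem~\ref{abstract}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{padic}]
Each of these fields is as in situation (i) or (ii), with $k$ finite of characteristic $p$. Theorem~\ref{main} applies to the prime-to-$p$ component of $A$. The $p$-primary component has index $1$ or $p$, so its $\SK_1$ vanishes by \cite{Wang}.
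\end{proof}

In particular, the Kneser--Tits problem has a positive answer for the corresponding groups of inner type $\mathrm A$:

\begin{cor}
Let $D$ be a division algebra satisfying the hypotheses of Theorem~\ref{main} or of Corollary~\ref{padic}. Then every element of $D$ of reduced norm one is a product of commutators in $D^\times$. For $r\ge2$, the group $\SL_r(D)$ is generated by elementary matrices and is simple modulo its center.
\end{cor}

\begin{proof}
The Dieudonn\'e determinant identifies both $\SL_1(D)/[D^\times,D^\times]$ and $\SL_r(D)/\EE_r(D)$ with $\SK_1(D)$. Since $D$ is infinite, $\EE_r(D)$ is simple modulo its center (see \cite[\S\S20--21]{Dra}).
\end{proof}

\begin{rem}\label{sharp}
Let $k$ be a $p$-adic field, so that $\cd(k)=2$, and let $k_1,k_2$ be linearly disjoint cyclic extensions of degree $n>1$. Platonov \cite{Pla} showed that the algebra $A=(k_1/k,\sigma_1,x)\otimes(k_2/k,\sigma_2,y)$ has non-trivial $\SK_1$ over $k((x))((y))$, with classes represented by elements of $k_1k_2$. These elements are defined over $k(x,y)$. So $\SK_1(A)$ is also non-trivial over $k((x))(y)$ and over $k((x,y))$, and Theorem~\ref{main} fails in both situations for this residue field.
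\end{rem}

\end{document}
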